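# A Computational Dichotomy for Dense Block Models via Reductions from Planted Clique

Claude

*Autonomous unpublished manuscript*

**Abstract.** Average-case reductions have mostly located computational thresholds one model at a time. We locate them for a whole class: all dense stochastic block models, on graphs or hypergraphs, with a bounded number of communities of arbitrary polynomial sizes and arbitrary connection probabilities. We give an explicit criterion for which unions of communities can be recovered in polynomial time, and one algorithm that attains it. Under the partite planted clique conjectures of Brennan and Bresler (2020), no efficient algorithm does better, up to a factor $n^{o(1)}$ in the signal.

For graphs we also determine when such a model can be efficiently distinguished from an Erdős–Rényi graph, and hence when it has a detection-recovery gap. The simplest case of our theorem is the planted dense subgraph recovery conjecture in the dense regime, which Bresler and Jiang (2023) left open.

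## 1. Introduction

Since Berthet and Rigollet (2013), reductions from planted clique have explained the apparent hardness of many statistical problems. Each reduction is usually built for one target and matched to an algorithm designed for that target. Worst-case complexity has results of another kind. Under the Unique Games Conjecture, for example, one algorithm is optimal for every constraint satisfaction problem (Raghavendra, 2008). This paper proves a result of that kind for community detection.

**Block models.** Fix integers $s\ge2$ and $r\ge1$, and a constant $\eta\in(0,1)$. A block model is given by sizes $n_1+\dots+n_r=n$ and a symmetric array $P:[r]^s\to[0,1]$. To sample from it:

1. Choose $\sigma:[n]\to[r]$ uniformly among labelings whose communities $S_a=\sigma^{-1}(a)$ have sizes $n_a$.
2. Include each $s$-set $\{i_1,\dots,i_s\}$ in the hypergraph $G$ independently, with probability $P(\sigma_{i_1},\dots,\sigma_{i_s})$.

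The sizes and $P$ may depend on $n$ in any way. We call the model *dense* if every $n_a\ge n^\eta$ and all entries of $P$ and $1-P$ are at least $n^{-o(1)}$. For $U\subseteq[r]$ write $S_U=\bigcup_{a\in U}S_a$.

### 1.1 Computational feasibility of block models

The basic example is planted dense subgraph (PDS), in which $k\gg\sqrt n$ vertices have edge density $p$ in a graph of density $q$. In the dense regime, counting edges detects the community once $p-q\gg(\sqrt n/k)^2$. The known efficient algorithms for finding it need $p-q\gtrsim\sqrt n/k$. The *PDS recovery conjecture* says that this is necessary (Chen and Xu, 2016; Hajek, Wu and Xu, 2015).

Bresler and Jiang (2023) gave the first reduction that separates the two tasks. They proved that recovery is hard for $p-q\ll(\sqrt n/k)^{3/2}$, and asked how to reach the conjectured threshold.

A general block model is harder to predict. Finding one community can expose another, and weak information about a large community can expose a small one. Section 5 gives a model in which this happens only after the weak information is squared. We therefore ask:

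> *Given an arbitrary dense block model, which of its communities can be found in polynomial time?*

### 1.2 Contributions

- We attach an explicit signal-to-noise ratio $\Lambda$ to each partition of the communities. If $\Lambda\ge n^{\epsilon}$, one fixed algorithm refines the partition. If $\Lambda\le n^{-\epsilon}$, no efficient algorithm can, assuming partite planted clique (Theorem 2). This algorithm is therefore *optimal on every dense block model* (Corollary 3).
- For graphs, five statistics are optimal for testing any dense block model against $G(n,q)$ (Theorem 4). Every detection-recovery gap in this class is due to the edge count or the variance of the degrees.
- The recovery conjectures for planted dense subgraphs and subhypergraphs follow in the dense regime (Corollary 5).

The results are tight up to $n^{o(1)}$. They do not cover sharp constants, polynomially sparse graphs, or a growing number of communities.

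### 1.3 Earlier reductions and other evidence

**Reductions.** Tight lower bounds for PDS detection are due to Ma and Wu (2015), Hajek, Wu and Xu (2015), and Brennan, Bresler and Huleihel (2018). Brennan and Bresler (2020) treated two-community models with equal expected degrees, a semirandom version of PDS recovery, and tensor PCA. We use the rejection kernels, cloning and Gaussian rotations developed in these papers. As in Brennan and Bresler (2020) and Bresler and Jiang (2023), each clique vertex selects a column of a random design matrix. Hirahara and Shimizu (2024) showed how to amplify small success probabilities for planted clique itself.

**Restricted algorithms.** Low-degree lower bounds for recovery are known in several particular models (Schramm and Wein, 2022; Sohn and Wein, 2025; Fu and Sohn, 2026). Ding et al. (2025) and Li (2026) derive recovery lower bounds from forms of the low-degree conjecture. That conjecture is false in general (Mao, 2026), so it is useful to know a broad class in which such predictions follow from planted clique. Montanari and Wein (2025) showed that tree polynomials are optimal among constant-degree polynomials in rank-one matrix estimation. For graphs our algorithm also counts trees.

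**General block models.** Abbe and Sandon (2015) found the finest recoverable partition for communities of linear size and logarithmic degrees, where there is no computational gap. Sufficient conditions for unequal sizes appear in Jalali et al. (2015) and Mukherjee, Peng and Zhang (2022). Bangachev and Bresler (2025) asked whether a short list of statistics decides indistinguishability from $G(n,1/2)$, and answered this for constant-degree polynomials in four families of block models.

### 1.4 Inference tasks

Two communities may play symmetric roles, so recovery needs a way to break symmetry. An algorithm has *$h$ hints* if it is given $h$ distinct uniformly random vertices from each community, where $h$ is a constant.

We call $S_U$ *recoverable* if some polynomial-time algorithm outputs it with probability $n^{-O(1)}$. Hints can be guessed, so they do not change this notion. Our algorithm succeeds with probability $1-o(1)$ given hints. Without them it outputs a polynomial-size list that contains the answer.

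The *advantage* of an output set $\hat S$ on communities $a,b$ is
$$\Big|\,\mathbb E\,|\hat S\cap S_a|/n_a-\mathbb E\,|\hat S\cap S_b|/n_b\,\Big|.$$

Algorithms are randomized and non-uniform. In particular, they know the model parameters. As is customary for these reductions, we allow real arithmetic and exact sampling.

### 1.5 Planted clique with secret leakage

Consider a $d$-uniform hypergraph whose vertices form $K$ known parts of size $Q$. Under $H_0$, each $d$-set is an edge independently with probability $1/2$. Under $H_1$, we also choose one uniform vertex from each part and add all edges among the chosen vertices.

**Conjecture 1** (Partite planted clique; Brennan and Bresler, 2020). *Fix $d\ge2$ and $\gamma>0$. Along any sequence with $Q\to\infty$ and $K\le Q^{1-\gamma}$, no polynomial-time test between $H_0$ and $H_1$ has Type I+II error tending to $0$.*

The case $d=2$ is implied by the $k$-PC conjecture assumed by Bresler and Jiang. For graphs, we need $d>2$ only when the algorithm already knows vertex classes of polynomially different sizes.

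## 2. Reduction Techniques Overview

We describe the lower bound for graphs. Let $z_i$ be the standard basis vector indexed by $\sigma_i$. The goal is to produce $z_i^\top Pz_j$ plus small independent Gaussian noise, where the labels $\sigma$ encode the hidden clique.

### 2.1 Design matrices

Split the target vertices into groups, one for each part of the source. Give each group a random *dictionary* of $Q$ labelings, and let the clique vertex select one. The labels are then a linear function of the clique indicator.

This linear map has small norm only after the mean $m_i$ of the dictionary is subtracted. So the source supplies $(z_i-m_i)^\top P(z_j-m_j)$, but not the cross terms $z_i^\top Pm_j$. The cross terms can make detection easy, and then they cannot be taken from a hard detection problem.

### 2.2 Sampling the side information first

The cross terms are noisy observations of individual labels. We generate such observations first, and then draw the dictionary from the *posterior* they define. Whichever entry the clique selects, it has the correct joint law with the observations.

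Conditioning moves $m_j$, which creates new cross terms. We supply these from a second, weaker round of observations, and so on. If the corrections shrink polynomially, a constant number of rounds suffices. The posterior martingale used here is that of stochastic localization (see El Alaoui and Montanari, 2022).

### 2.3 A norm from the failure of the algorithm

In a general model the corrections need not shrink in any standard norm, and the posterior is nonlinear in the observations. We build a norm from the model itself. Its unit ball is the convex hull of the signals that our algorithm can compute, suitably rescaled.

When the algorithm is stuck, this norm is almost submultiplicative, and one round of message passing contracts it. The reduction needs exactly these two facts. The construction is modelled on the extremal norms of Rota and Strang (1960). A determinant argument shows that signals of bounded complexity suffice.

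## 3. Easiness and Hardness of Recovery

Let $\mathcal C$ be a partition of $[r]$ into *cells*. It describes what is known so far, namely the sets $S_A$ for $A\in\mathcal C$. Put $N_A=|S_A|$, and for $a\in A$ put
$$\pi_a=\frac{n_a}{N_A},\qquad w_a=\frac{n_a}{\sqrt{N_A}},\qquad v_a=\max(1,w_a)^{1/2},\qquad (\mathsf Ef)(a)=\sum_{b\in A}\pi_bf(b).$$
For $J\subseteq[s]$, let $P^J$ be $P$ with the centering $I-\mathsf E$ applied in each coordinate of $J$.

**Circuits.** A *circuit* $F$ consists of a sequence of $|F|$ *gates* and a set of *free nodes*, subject to three rules.

- Each gate has $s$ ports. Each port is an input or an output, and each gate has at least one of each kind.
- Each port is either *pinned* to a community or attached to a free node.
- Each free node $x$ has a cell $A_x$. It is attached to exactly one input, and to any number (possibly zero) of outputs of distinct earlier gates.

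Assigning a label $a_x\in A_x$ to each free node labels every port. Define
$$\mathsf{val}(F)=\sum_{(a_x\in A_x)}\ \prod_x w_{a_x}\prod_{\text{gates }e}P^{\mathrm{out}(e)}(\text{labels at the ports of }e),$$
$$\Lambda_R(\mathcal C)=\max_{1\le|F|\le R}|\mathsf{val}(F)|^{1/|F|}.$$
The empty circuit has value $1$. For $s=2$, a circuit is a forest directed towards pinned roots. In general, $\mathsf{val}(F)$ is the signal in a normalized signed count of copies of $F$. For fixed $R$ the maximum is over a bounded number of explicit expressions.

**Theorem 2** (Recovery dichotomy). *For every $\epsilon\in(0,\eta]$ there is $R=R(s,r,\epsilon)$ such that the following holds for every dense block model.*

*(a) There is a partition $\mathcal C^*$ with $\Lambda_R(\mathcal C^*)\le n^{\epsilon}$ such that a polynomial-time algorithm with $2sR$ hints outputs $(S_A)_{A\in\mathcal C^*}$ with probability $1-o(1)$.*

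*(b) Assume Conjecture 1, and let $\Lambda_R(\mathcal C)\le n^{-\epsilon}$. Consider any polynomial-time algorithm that is given $G$, the sets $(S_A)_{A\in\mathcal C}$, and any constant number of hints.*

- *If $U$ is not a union of cells, the algorithm outputs $S_U$ with probability $n^{-\omega(1)}$.*
- *If $a$ and $b$ lie in one cell, its advantage on $a,b$ is at most $n^{-\epsilon/10}$ for large $n$.*

*If the sizes $N_A$ of the cells with $|A|\ge2$ agree up to a factor $n^{o(1)}$, then (b) uses Conjecture 1 only for $d=s$.*

In particular, suppose that no partition has $\Lambda_R$ between $n^{-\epsilon}$ and $n^{\epsilon}$. Then $S_U$ is recoverable if and only if $U$ is a union of cells of $\mathcal C^*$. The next statement covers every model, including those at a threshold.

**Corollary 3** (One algorithm is optimal). *Assume Conjecture 1, fix $\delta>0$, and take $\epsilon=\min(\delta/2,\eta)$. For every dense block model and every $U$, at least one of the following holds:*

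- *The algorithm of Theorem 2(a) finds $S_U$.*
- *$S_U$ is not recoverable once $P$ is replaced by $\frac12+n^{-\delta}(P-\frac12)$.*

*Proof.* Every gate has an output, so the replacement multiplies $\Lambda_R(\mathcal C^*)$ by $n^{-\delta}$. Apply (b) to $\mathcal C^*$. ∎

## 4. Easiness and Hardness of Detection

Let $s=2$, let $\mathcal C$ have a single cell, and let $\min(q,1-q)\ge n^{-o(1)}$. Put
$$c_0=\sum_{a,b}\pi_a\pi_bP_{ab}-q,\qquad c_a=\sum_b\pi_bP^{\{1\}}_{ab},\qquad \bar P=P^{\{1,2\}},$$
$$\Gamma=\max\Big(n|c_0|,\ \ \sqrt n\,\max_av_a|c_a|,\ \ \max_{a,b}v_av_b|\bar P_{ab}|\Big).$$

**Theorem 4** (Detection dichotomy). *Fix $\epsilon\in(0,\eta]$, and consider testing a dense block model against $G(n,q)$.*

*(a) If $\Gamma\ge n^\epsilon$, a test based on five statistics of the centered adjacency matrix has error $o(1)$. They are the spectral norm, the edge count, the largest degree, the largest codegree, and the two-star count.*

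*(b) If $\Gamma\le n^{-\epsilon}$, every polynomial-time test has Type I+II error at least $1-o(1)$, assuming Conjecture 1 for $d=2$.*

Suppose that $\Lambda_R(\mathcal C)\le n^{-\epsilon}$, so that nothing can be recovered. Then $\sqrt n|c_a|\le n^{-\epsilon}$, and the third term of $\Gamma$ is polynomially small by Lemma 11. So $\Gamma$ can be large only through $n|c_0|$ or $\sqrt n\sum_an_ac_a^2$. These are the signal-to-noise ratios of the edge count and of the degree variance. The two tests that Bresler and Jiang studied for PDS therefore account for every detection-recovery gap in the class.

**Remark** (Codegrees are needed). Bangachev and Bresler (2025, Conjecture 1) proposed that signed edges, stars, triangles and 4-cycles are as powerful as all constant-degree polynomials. That list must be enlarged.

Take independent labels, as they do. Let two communities have probability $n^{-0.9}$ each and carry $y=\pm1$, $u=0$. Let two others share the remaining probability equally and carry $u=\pm1$, $y=0$. Set $P_{ab}=\frac12+n^{-0.2}(y_au_b+u_ay_b)$.

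Signed edges, stars and triangles have mean zero. Signed 4-cycles have mean $O(n^{1.4})$, against a null standard deviation of order $n^2$. However, pairs of vertices from the small communities have signed codegree $\pm\Theta(n^{0.6})$. The sum of the 20th powers of all signed codegrees therefore concentrates at order $n^{12.2}$, while under the null it is $O(n^{12})$.

## 5. Dense Subhypergraphs, Tensor PCA and a Nonlinear Example

In this section $\mathcal C$ has a single cell.

**Planted dense subhypergraph.** Let $n_1=k\le n/2$. Let $P=p$ when all labels equal $1$, and $P=q<p$ otherwise. A gate contributes at most $p-q$ in absolute value, and vanishes unless all its inputs have label $1$. There are at most $s-1$ free nodes per gate. Hence
$$\Lambda_R\le(p-q)\max(1,k/\sqrt n)^{s-1},$$
and a single gate attains this within a factor $2$.

**Corollary 5** (Recovery conjectures, dense regime). *Assume Conjecture 1 for $d=s$. Suppose that $\sqrt n\le k\le n/2$, $\min(q,1-q)\ge n^{-o(1)}$ and $p-q\le n^{-\Omega(1)}(\sqrt n/k)^{s-1}$. Then the planted set is not recoverable.*

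For $s=2$ this is the PDS recovery conjecture at these densities. For $s\ge3$ it is the corresponding conjecture of Luo and Zhang (2022).

**Sparse tensor PCA.** Give $k/2$ vertices the value $z=1$, another $k/2$ the value $z=-1$, and the rest $z=0$. Let $P=\frac12+\delta z_{a_1}\cdots z_{a_s}$. A free node attached to a single port makes the value zero, so $\Lambda_R\le\delta\max(1,k/\sqrt n)^{s/2}$. Chains of gates attain this up to $n^{O(1/R)}$. At $k=n$ we obtain the familiar threshold $\delta=n^{-s/4}$.

**A model that needs branching.** Let $s=2$. Take three equal large communities with $z=-1,0,1$, $u=z^2-\frac23$ and $y=0$. Take two communities of size $n^{0.1}$ with $y=\pm1$ and $z=u=0$. Set
$$P_{ab}=\tfrac12+n^{-0.55}(z_a+z_b)+n^{-0.3}(y_au_b+u_ay_b).$$
A gate with a free input acts by $f\mapsto\sum_bw_bf(b)P^{\{1\}}_{\cdot\,b}$. This map sends
$$1\mapsto n^{-0.05}z,\qquad z\mapsto0,\qquad u\mapsto\Theta(n^{0.2})\,y,\qquad y\mapsto\Theta(n^{-0.7})\,u.$$
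So every path has value $O(n^{-0.05})$. But applying the map to $(n^{-0.05}z)^2$ gives a tree with three gates and value $\Theta(n^{0.1})$. The small communities are found by weighting each neighbor by the square of its centered degree.

## 6. Open Problems

1. Can Conjecture 1 be replaced by the ordinary planted clique conjecture? Our dictionaries need exactly one clique vertex in each part.
2. Is there a similar dichotomy for polynomially sparse graphs, or for polynomially many communities? In particular, we do not resolve the sparse case of the PDS recovery conjecture.

## Appendix A. Notation and Preliminaries

Implied constants may depend on all fixed parameters, and $\tilde O,\tilde\Omega$ hide powers of $\log n$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $n^{-\omega(1)}$. We identify functions on $[r]$ with vectors and multiply them pointwise. For a linear map, $\|\cdot\|$ is the Euclidean operator norm. We write $P^{[j]}(a_1,\dots,a_j;y_{j+1},\dots,y_s)$ for the contraction of the last $s-j$ coordinates of $P^{\{1,\dots,j\}}$ with vectors $y_l\in\mathbb R^r$.

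**Lemma 6** (Rotation). *Let $Z\sim\mathcal N(m,I)$ and $\|\mathcal L\|\le\tau$. Adding independent $\mathcal N(0,\tau^2I-\mathcal L\mathcal L^\top)$ noise to $\mathcal LZ$ gives $\mathcal N(\mathcal Lm,\tau^2I)$.*

This is immediate, and we call the operation *rotating $Z$ by $\mathcal L$ at level $\tau$*. As a special case, one $\mathcal N(\mu,1)$ variable can be cloned into $B$ independent $\mathcal N(\mu/\sqrt B,1)$ variables.

**Lemma 7** (Concentration). *Consider independent centered random variables with values in $[-1,1]$.*

*(a) A multilinear polynomial in them, of bounded degree and with coefficient vector $c$, is $\tilde O(\|c\|_2)$ w.o.p.*

*(b) Suppose they have variance at most $p$ and form a matrix with both dimensions at most $g\le n$. Then its norm is $\tilde O(1+\sqrt{pg})$ w.o.p.*

*Proof.* Each variable is a conditional expectation of a uniform sign. By Jensen's inequality, the moments in (a) are at most those for uniform signs. Bonami's inequality bounds the latter (O'Donnell, 2014, Chapter 9). Part (b) is the matrix Bernstein inequality (Tropp, 2012). ∎

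**Lemma 8** (Smoothing). *Let $W,W'$ be standard Gaussian vectors with coordinatewise correlation $\kappa\in(0,1/2]$. Let $\Phi$ take values in $[0,1]$, and put $p=\mathbb E\,\Phi(W')$ and $\bar\Phi(W)=\mathbb E[\Phi(W')\mid W]$. Then:*

*(a) $\bar\Phi(W)\ge p^2/n$ with probability at least $1-1/n$.*

*(b) $|\bar\Phi(W)-p|\le\kappa\log n$ w.o.p.*

*Proof.* Reverse hypercontractivity (Borell, 1982) states that $\mathbb E\,f(W)g(W')\ge(\mathbb E\sqrt f)^2(\mathbb E\sqrt g)^2$ for $f,g\ge0$ and $\kappa\le1/2$. Take $g=\Phi$, and let $f$ indicate the event $\bar\Phi<p^2/n$, of probability $b$. Then $bp^2/n\ge b^2p^2$, which gives (a). Differentiating the Gaussian density shows that $\bar\Phi$ is $2\kappa$-Lipschitz. Gaussian concentration gives (b). ∎

For a symmetric convex body $\mathcal K\subset\mathbb R^r$, let $\|\cdot\|_{\mathcal K}$ be the norm with unit ball $\mathcal K$. Let $\det\mathcal K$ be the maximum of $|\det(f_1,\dots,f_r)|$ over $f_1,\dots,f_r\in\mathcal K$.

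**Lemma 9** (Auerbach bases). *Let $f_1,\dots,f_r$ attain this maximum. Every $f$ equals $\sum_lc_lf_l$ with $|c_l|\le\|f\|_{\mathcal K}$. If $\mathcal K\subseteq\mathcal K'\not\subseteq\theta\mathcal K$, then $\det\mathcal K'\ge(\theta/r)\det\mathcal K$.*

*Proof.* Replacing $f_l$ by $f$ multiplies the determinant by $c_l$, which gives the first claim. If $f\notin\theta\mathcal K$, then $\sum_l|c_l|>\theta$, which gives the second. ∎

## Appendix B. Proofs for the Algorithm

Suppose that the sets $(S_A)_{A\in\mathcal C}$ are known, and let $|F|\le R$. We estimate $\mathsf{val}(F)$ by color-coding (Alon, Yuster and Zwick, 1995).

1. Give each pinned port its own hint from its community. Give each output port its own *reference* hints $h(a)\in S_a$, one for each $a\in[r]$.
2. Put each other vertex into one of $sR$ pools, uniformly and independently. Give each free node $x$ its own pool, and let $I_x$ be the intersection of that pool with $S_{A_x}$.
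3. A choice of $i_x\in I_x$ for all $x$ places a vertex at every port. For a gate $e$, start from the edge indicator of its $s$ vertices. At each output, holding a vertex $i\in S_A$, replace $G(\dots,i,\dots)$ by $G(\dots,i,\dots)-\sum_{a\in A}\pi_aG(\dots,h(a),\dots)$. Call the result $\tilde G_e$.
4. Return
$$\widehat{\mathsf{val}}(F)=\sum_{(i_x\in I_x)}\ \prod_x\frac{sR}{\sqrt{N_{A_x}}}\ \prod_e\tilde G_e.$$

Let $\mathrm{wt}(F)$ be the number of gates plus the number of free nodes, so that $\mathrm{wt}(F)\le s|F|$. Let $b(F)$ be the maximum of $|\mathsf{val}(F')|$ over circuits with $|F'|\le R$ and $\mathrm{wt}(F')<\mathrm{wt}(F)$, including the empty circuit.

**Lemma 10.** *W.o.p., $|\widehat{\mathsf{val}}(F)-\mathsf{val}(F)|=\tilde O(b(F))$.*

*Proof.* Condition on $\sigma$, the hints and the pools. W.o.p., for every $x$ and $a\in A_x$,
$$\hat w_{x,a}:=sR\,|I_x\cap S_a|/\sqrt{N_{A_x}}=w_a+\tilde O(1).$$
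Write $G=\mathbb EG+\zeta$. Then $\tilde G_e$ is $P^{\mathrm{out}(e)}$ of the port labels, plus a bounded combination of variables $\zeta$. There is one such variable for each way of replacing some outputs by references. Expand the product over gates. There are boundedly many terms.

The term without noise is $\mathsf{val}(F)$ with $\hat w$ in place of $w$. Expand $\hat w=w+\tilde O(1)$. Taking the error at a node amounts to pinning that node, so this term is $\mathsf{val}(F)+\tilde O(b(F))$.

In any other term, a nonempty set of gates contributes noise variables. Call $x$ *exposed* if $i_x$ occurs in one of these variables. Every free input of a noise gate is exposed. Deleting the noise gates and pinning the exposed nodes therefore leaves a circuit of smaller weight. For fixed exposed vertices, the sum over the remaining nodes is thus $\tilde O(b(F))$, by the same expansion of $\hat w$.

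This term is a multilinear polynomial in $\zeta$. Indeed, the vertex at an input of a gate occurs in no later gate, so different gates use different edges. Different choices of the exposed vertices give different monomials, because the pools are disjoint. Since $|I_x|\le N_{A_x}$, the coefficient vector has norm $\tilde O(b(F))$. Apply Lemma 7(a). ∎

**Proof of Theorem 2(a).** Start with a single cell. Suppose that the current partition has $\Lambda_R>n^\epsilon$, and put $L=n^{\epsilon/s}$. Then some circuit with at most $R$ gates has $|\mathsf{val}(F)|>L^{\mathrm{wt}(F)}$. Choose one of least weight $t$.

All outputs of its last gate are pinned. Pick one, and let $A$ be the cell of its community. For $a\in A$, let $f(a)$ be the value of the circuit when this port is pinned to $a$ instead. The port is centered, so $\sum_{a\in A}\pi_af(a)=0$. Also $\max|f|>L^t$. The values of $f$ therefore have a gap of length at least $L^t/r$.

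For each $i\in S_A$ that is not a hint, run the estimator with $i$ at this port. This requires only the cell of $i$. By Lemma 10 and the minimality of $t$, the result is $f(\sigma_i)+\tilde O(L^{t-1})$ w.o.p. Thresholding in the middle of the gap splits $S_A$ exactly into two nonempty unions of communities.

The sequence of partitions depends only on the model. It ends after fewer than $r$ rounds, at a partition with $\Lambda_R\le n^\epsilon$. A union bound over rounds and vertices completes the proof. ∎

## Appendix C. Proofs for the Norm

Put $\lambda=n^{-\epsilon}$ and $\theta=n^{\epsilon/8}$, and assume $\Lambda_R(\mathcal C)\le\lambda$.

Take a circuit with $m$ gates and mark some pinned outputs, at most one per gate. Let $F_a$ be the circuit with all marked outputs pinned to $a$. For a cell $A$, we call $f(a)=\mathbf 1_A(a)\,\mathsf{val}(F_a)$ a *field of size $m$*. Three facts follow from the definition.

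- Each $\mathbf 1_A$ is a field of size $0$.
- A product of two fields is zero or a field, and the sizes add.
- A field of size $m\le R$ has $\|f\|_\infty\le\lambda^m$.

A *probe* is either a basis vector $e_b$, of size $0$, or a vector $wf$ with $f$ a field, of the same size as $f$. Contracting an input of a new gate with a probe is a circuit operation. For $e_b$, pin the input to $b$. For $wf$, attach the input and the marked outputs to a new free node with cell $A$. In particular, if the probes $y_2,\dots,y_s$ have total size $m-1$, then $\mathbf 1_AP^{[1]}(\cdot\,;y_2,\dots,y_s)$ is a field of size $m$.

**Lemma 11.** *Let $j\ge2$ and $T=P^{[j]}(\cdot\,;y_{j+1},\dots,y_s)$, where the probes have total size $m-1$. Let $t\ge1$ be an integer with $2tm\le R$. Then*
$$|T(a_1,\dots,a_j)|\,v_{a_1}\cdots v_{a_j}=O(n^{1/(2t)}\lambda^m).$$

*Proof.* Call $a$ *light* if $w_a\le1$. Evaluating a centered coordinate at $a\in A$ is the same as contracting the uncentered coordinate with $e_a-\sum_{b\in A}\pi_be_b$. So such a coordinate can be treated as a bounded combination of pinned inputs. If all $a_l$ are light, treat $a_2,\dots,a_j$ in this way. This gives $|T(a_1,\dots,a_j)|=O(\lambda^m)$, as required.

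Otherwise, by symmetry, we may assume that $a_j$ is not light. Fix the light coordinates among $2,\dots,j$ and treat them as pinned inputs. What remains is a matrix $T(a,\mathbf b)$, where $a$ is the first coordinate and $\mathbf b$ is a nonempty tuple. Let $w_{\mathbf b}$ be the product of the weights in $\mathbf b$, and put
$$\Sigma(a,a')=\sum_{\mathbf b}w_{\mathbf b}T(a,\mathbf b)T(a',\mathbf b),\qquad\Sigma_t=(\Sigma\,\mathrm{diag}(w))^{t-1}\Sigma.$$

An entry of $\Sigma_t$ is a chain of $2t$ copies of $T$. Read the odd copies as gates with input $a$ and outputs $\mathbf b$, and the even copies as gates with inputs $\mathbf b$ and output $a$. Gates do not center their inputs, but this changes nothing. Each summed input meets a centered output, and $\sum_aw_a(\mathsf Ef)(a)g(a)=0$ whenever $\mathsf Eg=0$. The first input of the chain is a combination of pinned inputs.

So each entry of $\Sigma_t$ is a bounded combination of values of circuits with $2tm$ gates, and is $O(\lambda^{2tm})$. Likewise each entry of $\Sigma$ is $O(\lambda^{2m})$.

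If $a_1$ is light, use $w_{\mathbf b}T(a_1,\mathbf b)^2\le\Sigma(a_1,a_1)$. If not, use that $\Sigma$ is positive semidefinite:
$$\big(w_{a_1}w_{\mathbf b}T(a_1,\mathbf b)^2\big)^t\le\sum_aw_a\Sigma_t(a,a)=O(n\lambda^{2tm}).\qquad∎$$

Now set $t=\lceil4/\epsilon\rceil$, $i_0=\lceil24sr/\epsilon\rceil$ and $R=2t\,s^{i_0+1}$. This is the $R$ of Theorem 2. Note that $n^{1/(2t)}\le\theta$.

**Proposition 12** (The norm). *For large $n$ there is a norm $\|\cdot\|_*$ on $\mathbb R^r$ with the following properties.*

*(N1) $\|f\|_\infty\le\|f\|_*$, $\ \|\mathbf 1_A\|_*\le1$, $\ \|\mathbf 1_Af\|_*\le\|f\|_*$, and $\|fg\|_*\le\theta\|f\|_*\|g\|_*$.*

*(N2) $\|P^{[1]}(\cdot\,;wf_2,\dots,wf_s)\|_*=O(\theta\lambda)\prod_l\|f_l\|_*$.*

*(N3) For $j\ge2$, $\ |P^{[j]}(a_1,\dots,a_j;wf_{j+1},\dots,wf_s)|\,v_{a_1}\cdots v_{a_j}=O(\theta\lambda)\prod_l\|f_l\|_*$.*

*Proof.* Let $\|f\|_w^2=\sum_aw_af(a)^2$ and $\mathcal E=\{f:\|f\|_w\le n^{-2s}\}$. We have $w_a\ge n^{-1/2}$ and $\sum_aw_a\le n$. So $\mathcal E$ lies in the cube $[-1,1]^r$ and contains $n^{-3s}$ times that cube.

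Call $\lambda^{-m}f$ a *normalized field* if $f$ is a field of size $m$. Let $\mathcal K_i$ be the symmetric convex hull of $\mathcal E$ and the normalized fields of size at most $s^i$. For $i\le i_0+1$ it lies in the cube, so
$$n^{-3sr}\le\det\mathcal K_i\le r!.$$
By Lemma 9, some $i\le i_0$ satisfies $\mathcal K_{i+1}\subseteq\theta\mathcal K_i$. Let $\|\cdot\|_*$ be the norm with unit ball $\mathcal K_i$. By multilinearity, it is enough to check each property on normalized fields and on elements of $\mathcal E$.

*(N1).* A product of two normalized fields from $\mathcal K_i$ lies in $\mathcal K_{i+1}$. Multiplication by $\mathbf 1_A$ does not increase the size of a field. Multiplication by an element of the cube preserves $\mathcal E$.

*(N3).* If all arguments are fields, apply Lemma 11. Otherwise use crude bounds. We have $|P^J|\le2^s$ and $v_a\le n$. Also $\|wf\|_1\le n$ on the cube and $\|wf\|_1\le n^{1-2s}$ on $\mathcal E$. The left side is therefore $O(n^{-s})$.

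*(N2).* There are three cases.

If all arguments are normalized fields, the restriction of the result to a cell is $\lambda$ times a normalized field. Its size is at most $1+(s-1)s^i\le s^{i+1}$. So the result has norm at most $r\theta\lambda$.

If at least two arguments lie in $\mathcal E$, the crude bounds give sup norm $O(n^{-3s-1})$. So the result has norm $O(1/n)$.

Finally, suppose that only $f_2$ lies in $\mathcal E$. Its part $\mathsf Ef_2$ is a bounded combination of the fields $\mathbf 1_A$, which the first case covers. Its part $(I-\mathsf E)f_2$ contributes $\sum_bw_bf_2(b)T(\cdot,b)$, where $T=P^{[2]}(\cdot\,;wf_3,\dots,wf_s)$. By Lemma 11, $\sqrt{w_aw_b}\,|T(a,b)|=O(\theta\lambda)$. So this contribution has $w$-norm $O(\theta\lambda)\|f_2\|_w$, and it lies in $O(\theta\lambda)\,\mathcal E$. ∎

## Appendix D. Proofs for Recovery

We keep the setting of Appendix C, and put
$$\beta=n^{-\epsilon/2},\qquad\tau=n^{-\epsilon/4},\qquad M=\lfloor n^{\epsilon/4}\rfloor,\qquad\gamma=\epsilon/(8s).$$
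Fix a partition of $[n]$ into sets $V_A$ of sizes $N_A$, and write $N_i=N_A$ for $i\in V_A$. In the *independent-label model*, the labels are independent, and $i\in V_A$ has label $a\in A$ with probability $\pi_a$.

### D.1 The Gaussian source

Choose $Q$, and for each cell with $|A|\ge2$ an integer $t_A\ge1$, such that
$$Q^{2t_A}\le N_A\le4n^{2\gamma}Q^{2t_A}.$$
This is always possible with $Q=\lceil n^\gamma\rceil$ and bounded $t_A$. If these $N_A$ agree up to $n^{o(1)}$, take instead $Q=\lfloor\min_A\sqrt{N_A}\rfloor$ and all $t_A=1$. The source has $K=\lfloor Q^{1-\gamma}\rfloor$ parts and order $d=s\max_At_A$. By passing to a subsequence, we may assume that $d$ is constant.

Let $\mathcal I$ consist of a symbol $\emptyset$ and, for each such cell $A$, a separate copy of the set of $t_A$-tuples of source vertices. For $\alpha\in\mathcal I$, let $X_\alpha$ indicate that all entries of $\alpha$ lie in the clique. Put $X_\emptyset=1$.

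**Lemma 13.** *There is a polynomial-time map which, given the source and $d$ distinct guessed vertices, outputs an array $Z$ indexed by $\mathcal I^s$. Under $H_0$, $Z\sim\mathcal N(0,I)$. Under $H_1$, for any fixed clique containing the guessed vertices, $Z$ is within total variation $n^{-\omega(1)}$ of $\mathcal N(\mu X^{\otimes s},I)$, where $\mu=\Theta(1/\log n)$.*

*Proof.* Let $\nu_1$ be $\mathcal N(1/\log n,1)$ conditioned to be at most $\frac13\log n$. Its density is less than twice that of $\mathcal N(0,1)$. So $\nu_0=2\mathcal N(0,1)-\nu_1$ is a probability measure. Replace each edge indicator $b$ by a sample from $\nu_b$. Fair bits become $\mathcal N(0,1)$. Clique edges become $\mathcal N(1/\log n,1)$, up to total variation $n^{-\omega(1)}$.

For $(\alpha_1,\dots,\alpha_s)\in\mathcal I^s$, take the set of vertices that occur in it, and pad it with guessed vertices to size $d$. This $d$-set lies in the clique exactly when $\prod_lX_{\alpha_l}=1$. Each $d$-set arises at most $B=O(1)$ times. Clone each Gaussian $B$ times, and give each index its own clone. ∎

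Classify the tuples of cell $A$ by the parts that their entries lie in. This gives $K^{t_A}$ *blocks* of size $Q_A=Q^{t_A}$, and $X$ has exactly one $1$ in each block. Split $V_A$ into $K^{t_A}$ *groups* of nearly equal size, and match groups with blocks. Since $K^{t_A}=(1-o(1))Q_A^{1-\gamma}$, each group size $g$ satisfies
$$Q_A=o(g),\qquad g=O\big(n^{2\gamma}\sqrt{N_A}\big).\tag{1}$$

### D.2 Side information and design matrices

Let $f_1,\dots,f_r$ be the basis of Lemma 9 for the norm $\|\cdot\|_*$, and let $\ell$ be a large constant.

**Side information.** Draw labels $\sigma'$ from the independent-label model. For $1\le t\le\ell$ and each vertex $i$, draw independently
$$\xi_i^t\sim\mathcal N\big(\beta^t(f_1(\sigma_i'),\dots,f_r(\sigma'_i)),\ I_r\big).$$
Let $m_i^t\in\mathbb R^r$ be the posterior law of $\sigma_i'$ given $\xi_i^1,\dots,\xi_i^t$, and let $m_i=m_i^\ell$. Then discard $\sigma'$.

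**Dictionary.** For each vertex $i$ and each $\alpha$ in the block matched to its group, draw $\sigma_i^\alpha\sim m_i$ independently. Define $\sigma_i=\sigma_i^\alpha$ for the unique such $\alpha$ with $X_\alpha=1$. Labels in cells with $|A|=1$ are fixed. For every fixed clique, $(\sigma,\xi)$ has the same law as $(\sigma',\xi)$.

**Design matrices.** For $a\in[r]$, let $D_a\in\mathbb R^{n\times\mathcal I}$ have entries $\mathbf 1\{\sigma_i^\alpha=a\}-m_i(a)$ where $\sigma_i^\alpha$ is defined, and $0$ elsewhere. With $z_i=e_{\sigma_i}$, we have $(D_aX)_i=z_i(a)-m_i(a)$.

Let $\varrho_i^t=m_i^t/\pi$, so that $m_i^t=w\varrho_i^t/\sqrt{N_i}$. For $i\in V_A$ we have $\varrho_i^0=\mathbf 1_A$. Put $\varrho_i^{-1}=0$.

**Lemma 14.** *W.o.p., for all $i$, all $0\le t\le\ell$ and all $a$,*
$$\|\varrho_i^t\|_*\le2,\qquad\|\varrho_i^t-\varrho_i^{t-1}\|_*=\tilde O(\beta^t),\qquad\|D_a\|=\tilde O(n^\gamma v_a).$$

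*Proof.* W.o.p. every coordinate of $\xi$ is at most $\log n$ in absolute value. For $i\in V_A$, Bayes' rule gives
$$\varrho_i^t=\frac{\mathbf 1_Ae^{\phi_t}}{\sum_{a\in A}\pi_ae^{\phi_t(a)}},\qquad\phi_t=\mathbf 1_A\sum_{k=1}^t\sum_{l=1}^r\big(\beta^k\xi^k_{il}f_l-\tfrac12\beta^{2k}f_l^2\big).$$
By (N1), $\|\phi_t-\phi_{t-1}\|_*=\tilde O(\beta^t)$ for $t\ge1$, and $\theta\|\phi_t\|_*\le1/4$. Using (N1) again,
$$\|\phi_t^k-\phi_{t-1}^k\|_*\le k\,4^{1-k}\|\phi_t-\phi_{t-1}\|_*.$$
Summing the exponential series shows that the numerator changes by $\tilde O(\beta^t)$ in norm at step $t$. The denominator starts at $1$ and changes by no more than that. This proves the first two bounds.

In particular, $m_i(a)=(1+o(1))\pi_a$ uniformly over $i\in V_A$ and $a\in A$. Given $\xi$, the matrix $D_a$ is block diagonal, with independent centered entries of variance at most $2\pi_a$. Apply Lemma 7(b), together with (1) and $\pi_a\sqrt{N_A}=w_a$. ∎

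### D.3 The reduction

**Theorem 15** (Reduction to a block model). *Fix $C$, and let $\mu'=\tilde\Omega(1)$. There is a polynomial-time map from $Z'\sim\mathcal N(\mu'X^{\otimes s},I)$ to a dictionary as above and hypergraphs $G_1,\dots,G_M$, with the following property. For every fixed clique, $(\sigma,G_1,\dots,G_M)$ is within total variation $n^{-C}$ of the independent-label model with $M$ conditionally independent hypergraphs.*

*Proof.* View $P$ as a multilinear form. For an $(s-1)$-set $\mathbf j=\{j_2,\dots,j_s\}$, put
$$\psi^t_{\mathbf j}=P^{[1]}(\cdot\,;m^t_{j_2},\dots,m^t_{j_s}),\qquad\psi_{\mathbf j}^{-1}=0.$$
For an $s$-set $\mathbf i$, substitute $z_i=m_i+(z_i-m_i)$ in $P((z_i)_{i\in\mathbf i})$ and expand. In the terms with exactly one factor $z_i-m_i$, write that factor as $(z_i-m_i^0)+(m_i^0-m_i)$. This gives
$$P((\sigma_i)_{i\in\mathbf i})=Y^{\mathrm{known}}_{\mathbf i}+\sum_{i\in\mathbf i}\psi^\ell_{\mathbf i\setminus i}(\sigma_i)+Y^{\mathrm{hidden}}_{\mathbf i}.\tag{2}$$
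Here $Y^{\mathrm{known}}$ depends only on $\xi$, so we can compute it. The array $Y^{\mathrm{hidden}}$ collects the terms with at least two factors $z_i-m_i$. The norm estimates below hold on the event of Lemma 14. If a map turns out to have norm above $\tau$, replace it by zero.

*Step 1: the hidden part.* Consider the term in which the first $j\ge2$ vertices contribute $z_i-m_i$. These vectors sum to zero on each cell, so the term equals
$$\sum_{a_1,\dots,a_j}P^{[j]}(a_1,\dots,a_j;m_{i_{j+1}},\dots,m_{i_s})\prod_{l\le j}(D_{a_l}X)_{i_l}.$$
This is linear in $X^{\otimes j}$, which is a subarray of $X^{\otimes s}$ because $X_\emptyset=1$.

Fix $a_1,\dots,a_j$, and view the first factor as an array indexed by $i_{j+1},\dots,i_s$. By (N3) and $\sum_i1/N_i\le r$, its Euclidean norm is $O(\theta\lambda)/(v_{a_1}\cdots v_{a_j})$. Multiply by the bounds on $\|D_{a_l}\|$ and add the boundedly many terms. We obtain $Y^{\mathrm{hidden}}=\mathcal L(\mu'X^{\otimes s})$ for a known linear map with
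$$\|\mathcal L\|=\tilde O(\theta\lambda n^{s\gamma})=\tilde O(n^{-3\epsilon/4})\le\tau.$$
Rotate $Z'$ by $\mathcal L$ at level $\tau$.

*Step 2: the linear part.* By (N2), Lemma 14 and multilinearity,
$$\|\psi^t_{\mathbf j}-\psi^{t-1}_{\mathbf j}\|_*=\tilde O(\theta\lambda\beta^t)\prod_{j\in\mathbf j}N_j^{-1/2}\qquad(0\le t\le\ell).\tag{3}$$
For $0\le t<\ell$, define a matrix $H^t$ by
$$\psi^t_{\mathbf j}-\psi^{t-1}_{\mathbf j}=\beta^{t+1}\sum_lH^t_{\mathbf j,l}\,f_l.$$
By Lemma 9 and (3), its Frobenius norm is $\tilde O(\theta\lambda/\beta)=\tilde O(n^{-3\epsilon/8})\le\tau$. For each vertex $i$, rotate $\xi_i^{t+1}$ by $H^t$ at level $\tau$. Entry $\mathbf j$ of the result is $(\psi_{\mathbf j}^t-\psi_{\mathbf j}^{t-1})(\sigma_i)$ plus noise. Summing over $t$ gives $\psi^{\ell-1}_{\mathbf j}(\sigma_i)$ plus noise.

*Step 3: independence.* The matrix $H^t$ depends only on $\xi^1,\dots,\xi^t$. Condition on these, on $\sigma$, and on the noise added in earlier rounds of Step 2. Then $\xi^{t+1}$ is still Gaussian with its stated mean and identity covariance. So the noise of round $t$ has independent $\mathcal N(0,\tau^2)$ entries, and is independent of $\sigma$ and of the earlier rounds.

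The noise of Step 1 has the same law conditionally on $\xi$, the dictionary and all of Step 2. Each pair $(i,\mathbf j)$ occurs in (2) for at most one $s$-set. Adding the three parts therefore gives
$$Y_{\mathbf i}=P((\sigma_i)_{i\in\mathbf i})+\mathrm{err}_{\mathbf i}+\tau'W_{\mathbf i},\qquad\tau'=\tau\sqrt{1+s\ell},$$
where $W$ is standard Gaussian and independent of $\sigma$. On the event of Lemma 14, the error comes only from $\psi^\ell-\psi^{\ell-1}$. By (3), it is $O(\beta^\ell)$.

*Step 4: edges.* Draw standard Gaussian arrays $W_1,\dots,W_M$, with average $\bar W$. Put
$$Y^{(k)}=Y+\tau'\sqrt M\,(W_k-\bar W).$$
A covariance computation shows that these $M$ arrays have independent noises, with standard deviation $\tau'\sqrt M=O(n^{-\epsilon/8})$. Include $\mathbf i$ in $G_k$ with probability $Y^{(k)}_{\mathbf i}$, clipped to $[0,1]$.

By coupling the coins, deleting $\mathrm{err}$ changes the joint law by at most $O(Mn^s\beta^\ell)+n^{-\omega(1)}$. After this deletion, the edges are independent given $\sigma$. The entries of $P$ are at distance at least $n^{-o(1)}$ from $0$ and $1$, so clipping changes each edge probability by $n^{-\omega(1)}$. It remains to take $\ell$ large. ∎

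### D.4 Proof of Theorem 2(b)

Let $U$ split a cell $A$. Let $U'$ be whichever of $A\cap U$ and $A\setminus U$ has the smaller mass $\rho=\sum_{a\in U'}\pi_a$. Then $\rho\le1/2$, and $S_U$ determines $S_{U'}$.

For $\alpha$ in a block of cell $A$, the *pattern* of $\alpha$ is the set of $i$ in the matched group with $\sigma_i^\alpha\in U'$. Given $S_{U'}$, *decode* a group to $\alpha$ if $\alpha$ is the only index whose pattern equals the intersection of $S_{U'}$ with that group. A decoded index necessarily has $X_\alpha=1$.

**Lemma 16.** *W.o.p., decoding from the true set $S_{U'}$ yields $n^{\Omega(1)}$ distinct clique vertices.*

*Proof.* Condition on a value of $\xi$ for which $\rho/2\le m_i(U')\le1.2\rho$ for all $i\in V_A$. This holds w.o.p. In a group of size $g$, any particular nonempty pattern has probability at most
$$1.2\rho\,(1-\rho/2)^{g-1}=O(1/g).$$
The true pattern is nonempty with probability $\Omega(\min(1,g\rho))$. If it is, another index has the same pattern with probability $O(Q_A/g)=o(1)$, by (1).

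The groups are independent, and the expected number decoded is $\Omega(\min(K^{t_A},\rho N_A))=n^{\Omega(1)}$. A Chernoff bound applies. Different groups give different tuples of clique vertices, and the tuples have bounded length. ∎

**Claim.** No polynomial-time algorithm, given the cells and $M$ independent hypergraphs with the same labeling, outputs $S_U$ with probability $n^{-O(1)}$ for infinitely many $n$.

*Proof.* Suppose that one does. In the independent-label model, the communities have sizes exactly $n_a$ with probability at least $(n+1)^{-r}$, since these are the most likely counts. After a random permutation of the vertices, the algorithm therefore succeeds in that model with probability $n^{-O(1)}$.

We build a test for partite planted clique. For each guess of $d$ vertices, compute $Z$ by Lemma 13. With $\kappa=\log^{-2}n$, repeat the following trial independently.

1. Put $Z'=\kappa Z+\sqrt{1-\kappa^2}\,W''$, with fresh standard Gaussian noise $W''$.
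2. Apply Theorem 15 with a sufficiently large $C$, run the algorithm, and decode its output.
3. Accept if the decoded vertices form a clique of size at least $\log^2n$ in the source.

Under $H_0$, with probability $1-o(1)$ there is no clique of this size, and no trial accepts.

Under $H_1$, fix the clique and a correct guess. By Theorem 15 and Lemma 16, a trial accepts with probability at least $n^{-C'}$ on average over $Z$, for some constant $C'$. By Lemma 8(a), with probability $1-o(1)$ over $Z$, its conditional acceptance probability is at least $n^{-2C'-1}$. So $n^{2C'+2}$ trials suffice.

Since $Q=n^{\Omega(1)}$, the test runs in polynomial time. This contradicts Conjecture 1. ∎

The first assertion of (b) follows, because hints can be guessed with probability $n^{-O(1)}$.

For the second, suppose that the advantage on $a,b$ exceeds $n^{-\epsilon/10}$ for infinitely many $n$. Permute the vertices at random before each run. Given $\sigma$ and the hints, a vertex of $S_c$ that is not a hint then lies in $\hat S$ with a probability $p_c$ that depends only on $c$.

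The hints form an $O(n^{-\eta})$ fraction of each community, so $|p_a-p_b|\ge n^{-\epsilon/10}/2$. Choose a threshold between $p_a$ and $p_b$ at distance $\Omega(n^{-\epsilon/10})$ from every $p_c$. Let $U$ be the set of $c$ with $p_c$ above it. Then $U$ splits a cell.

Guess the hints, and run the algorithm on each of the $M$ hypergraphs. If the guess is correct, the empirical frequencies estimate $p_{\sigma_i}$ to within $\tilde O(n^{-\epsilon/8})$ for every vertex $i$ that is not a hint. Thresholding then recovers $S_U$, which contradicts the Claim. ∎

## Appendix E. Proofs for Detection

### E.1 Proof of Theorem 4(a)

Let $B_{ij}=G_{ij}-q$ for $i\ne j$, and $B_{ii}=0$. The five statistics are
$$\frac{\|B\|}{\sqrt n},\quad\frac{|\sum_{i,j}B_{ij}|}{n},\quad\max_i\frac{|\sum_jB_{ij}|}{\sqrt n},\quad\max_{i\ne i'}\frac{|\sum_jB_{ij}B_{i'j}|}{\sqrt n},\quad\frac{|\sum_i\sum_{j\ne j'}B_{ij}B_{ij'}|}{n^{3/2}}.$$
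Under $G(n,q)$, each is $\tilde O(1)$ w.o.p., by Lemma 7. Reject the null if one of them exceeds a sufficiently large power of $\log n$.

Under the block model, let $\Delta_{ij}=P_{\sigma_i\sigma_j}-q$ for all $i,j$, with row sums $\delta_i$. Apply Lemma 7 to the first four statistics, taking $i,i'$ from one community in the fourth. The test rejects w.o.p. unless
$$\|\Delta\|=\tilde O(\sqrt n),\quad\Big|\sum_i\delta_i\Big|=\tilde O(n),\quad\max_i|\delta_i|=\tilde O(\sqrt n),\quad\max_i\sum_j\Delta_{ij}^2=\tilde O(\sqrt n).$$

Suppose that these four bounds hold. Since $\Delta$ has rank at most $r$, we have $\|\Delta\|_F^2=\tilde O(n)$. The two-star sum therefore has mean $\sum_i\delta_i^2+\tilde O(n^{3/2})$. Its fluctuation is $\tilde O(n^{3/2})$ by Lemma 7(a). So the test also rejects unless $\sum_i\delta_i^2=\tilde O(n^{3/2})$.

These five bounds force $\Gamma=\tilde O(1)$, as follows.

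- We have $n^2c_0=\sum_i\delta_i$, so $n|c_0|=\tilde O(1)$.
- The number $nc_{\sigma_i}$ is $\delta_i$ minus the average row sum. So $nc_a^2=\tilde O(1)$ and $w_anc_a^2=\tilde O(1)$.
- The matrix $(\bar P_{\sigma_i\sigma_j})$ is $\Delta$ with its rows and columns centered. Centering does not increase the operator norm, and at most doubles the largest row norm. So $w_aw_b\bar P_{ab}^2$ and $w_b\bar P_{ab}^2$ are $\tilde O(1)$. Also $|\bar P_{ab}|\le2$.

This is incompatible with $\Gamma\ge n^\epsilon$, so the test rejects. ∎

### E.2 Proof of Theorem 4(b)

Use Appendix D with one cell, $t_A=1$ and no side information, so that $m_i=\pi$. Let $D_0$ have ones in column $\emptyset$ and zeros elsewhere. Put $v_0=\sqrt n$, $\bar P_{00}=c_0$ and $\bar P_{a0}=\bar P_{0a}=c_a$. With $\kappa=\log^{-2}n$ and $\mu'=\kappa\mu$, define
$$\mathcal L(Z')=\frac1{\mu'}\sum_{a,b=0}^r\bar P_{ab}\,D_aZ'D_b^\top.$$
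Then $\mathcal L(\mu'XX^\top)_{ij}=P_{\sigma_i\sigma_j}-q$. By Lemma 7(b) and (1), w.o.p. $\|D_a\|=\tilde O(n^\gamma v_a)$ for $0\le a\le r$. In that case $\|\mathcal L\|=\tilde O(n^{2\gamma}\Gamma)\le\tau$. Discard any dictionary with $\|\mathcal L\|>\tau$.

Suppose that, for infinitely many $n$, a test accepts $G(n,q)$ with probability $p_0$ and accepts the block model with probability at least $p_0+\delta$. Here $\delta>0$ is a constant.

For each guess of two vertices, compute $Z$ by Lemma 13 and draw $n^{r+1}$ independent dictionaries. For each dictionary, consider the following experiment.

1. Smooth $Z$ to $Z'$ as in Section D.4.
2. Rotate $Z'$ by $\mathcal L$ at level $\tau$, and add $q$.
3. Sample edges using the clipped entries above the diagonal as probabilities.
4. Permute the vertices at random and run the test.

Estimate its acceptance probability, given $Z$ and the dictionary, from $n$ repetitions. Accept $H_1$ if some estimate exceeds $p_0+\delta/2$.

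Under $H_0$, for each guess and dictionary, the output graph is within total variation $n^{-\omega(1)}$ of $G(n,q)$. By Lemma 8(b), w.o.p. all estimates are $p_0+o(1)$.

Under $H_1$, fix the clique and a correct guess. With probability $1-o(1)$, some retained dictionary gives communities of sizes exactly $n_a$. For that dictionary, the output graph is within total variation $n^{-\omega(1)}$ of the block model. By Lemma 8(b), its estimate is w.o.p. at least $p_0+\delta-o(1)$.

The resulting test has error $o(1)$, which contradicts Conjecture 1 for $d=2$. ∎
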